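\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\BA}{{\mathbb A}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\BK}{{\mathbb K}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\bff}{{\mathbf f}}

\begin{document}

\title[Non-Archimedean Green--Griffiths--Lang and Vojta]{On the Conjectures of Green--Griffiths--Lang and Vojta over Non-Archimedean Fields}
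\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The following second main theorem was conjectured by P. Griffiths \cite{G} and, in this sharp form, by P. Vojta \cite{V2}.

\begin{conj}\label{CONJ}
Let $X$ be a smooth complex projective variety, $D\subset X$ a divisor of simple normal crossings and $A$ an ample line bundle. For every $\varepsilon>0$ there is a proper Zariski closed subset $Z\subset X$ such that every entire curve $f$ with image not in $Z$ satisfies
\begin{equation}\label{E001}
T_{\omega_X+D}(f,r)\le N^{(1)}(f,D,r)+\varepsilon T_A(f,r)+O(1)
\end{equation}
for all $r$ outside a set of finite measure.
\end{conj}

\begin{rem}
In Vojta's dictionary, the characteristic function $T$ is a height, and $N^{(1)}$, which counts $f^{-1}(D)$ without multiplicities, is the logarithm of a radical. Thus \eqref{E001} is an $abc$ inequality in arbitrary dimension. When $\omega_X+D$ is big, it contains the Green--Griffiths--Lang conjecture: all nonconstant entire curves in $X\setminus D$ lie in one proper subvariety.
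\end{rem}

The counterpart of \eqref{E001} for curves over function fields is the $1+\varepsilon$ conjecture, proved by Yamanoi \cite{Y}, McQuillan \cite{M} and Chen \cite{C}. Guo, Hou and Xie have just settled Conjecture \ref{CONJ} for surfaces \cite{GHX1,GHX2}, following the announcement by OpenAI \cite{O} of Vojta's conjecture over number fields and of a geometric inequality for algebraic curves. In dimension at least three it is open.

The same questions arise over non-archimedean fields. There one knows degeneracy theorems for curves \cite{B}, for subvarieties of abelian and semi-abelian varieties \cite{Ch1,Mo} and for varieties with hyperbolic reduction \cite{JV}, and second main theorems for hyperplanes and hypersurfaces in $\BP^n$ \cite{KT,Ru}. To our knowledge, the Green--Griffiths--Lang conjecture was open even for surfaces. We will prove the analogues of both conjectures, in every dimension, when the residue characteristic is zero.

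Let $K$ be an algebraically closed field, complete for a nontrivial non-archimedean absolute value, with residue characteristic zero. Let
\[
B=\{r_-\le |z|\le r_+\},\qquad r_-<1<r_+,\quad r_\pm\in|K^\times|
\]
be an annulus with base point $z=1$. An analytic function $g=\sum c_jz^j$ on $B$ has two Gauss norms $|g|_\pm=\max|c_j|r_\pm^j$. For a quantity $\phi_\pm$ defined at both, we put $\langle\phi\rangle=\theta_+\phi_++\theta_-\phi_-$, where $\theta_++\theta_-=1$ and $\theta_+\log r_++\theta_-\log r_-=0$. For $\zeta\in B(K)$, $\zeta\ne1$, let
\begin{equation}\label{E002}
\varphi_\zeta=\frac{z-\zeta}{1-\zeta}\ \text{ if }|\zeta|\ge1,\qquad
\varphi_\zeta=\frac{z-\zeta}{z(1-\zeta)}\ \text{ if }|\zeta|<1.
\end{equation}
Then $\varphi_\zeta(1)=1$ and $|\varphi_\zeta|_\pm\ge1$. The Green function of $B$ is $G(\zeta)=\langle\log|\varphi_\zeta|\rangle\ge0$.

We metrize line bundles on a projective variety $X$ by writing them as differences of very ample ones and using the maximum norm of homogeneous coordinates. For an analytic map $f:B\to X$ and a generator $e$ of $f^*L$, we set
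\[
T_L(f)=\log\|e(1)\|-\langle\log\|e\|\rangle,\qquad
N^{(1)}(f,D)=\sum_{f(\zeta)\in D}G(\zeta).
\]
Every nonzero function on $B$ is a product of $\varphi_\zeta$'s and a unit $cz^j(1+g)$ with $|g|_\pm<1$. This gives the first main theorem: if $\psi$ is a section of $f^*L$ with $\psi(1)\ne0$ and $\|\psi\|_\pm\le1$, then
\begin{equation}\label{FMT}
\log\|\psi(1)\|+\sum_\zeta\ord_\zeta(\psi)\,G(\zeta)\le T_L(f).
\end{equation}
Finally, $\lambda_Z=-\log\dist(\cdot,Z)\ge0$ denotes a Weil function of a closed subset $Z$.

\begin{thm}\label{THM1}
Let $X$ be a smooth projective variety over $K$, $D\subset X$ a divisor of simple normal crossings and $A$ an ample line bundle. For every $\varepsilon>0$ there are a proper Zariski closed subset $Z\supset D$ and a constant $C$ such that
\begin{equation}\label{MAIN}
T_{\omega_X+D}(f)\le N^{(1)}(f,D)+\varepsilon T_A(f)+C\big(1+\lambda_Z(f(1))\big)
\end{equation}
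for every annulus $B$ and every analytic map $f:B\to X$ with $f(1)\notin Z$.
\end{thm}

If $f$ is defined on the disc $|z|\le r_+$, then as $r_-\to0$, $T_L(f)$ tends to the usual characteristic function centered at $1$ and $G(\zeta)$ tends to $\log(r_+/|\zeta-1|)$. So \eqref{MAIN} holds for discs, and \eqref{E001} holds over $K$ with no exceptional radii. Nothing is assumed on the reduction of $X$.

\begin{thm}\label{THM2}
Suppose that $\omega_X+D$ is big. Then there are a proper Zariski closed subset $Z\subset X$ and a constant $C$ with the following properties.
\begin{enumerate}
\item Every nonconstant analytic map from $\BA^1$ or $\Gm$ to $X\setminus D$ has its image in $Z$.
\item Every analytic map from a punctured disc to $X\setminus D$ whose image is not in $Z$ extends to a map from the disc to $X$.
\item Every analytic map $f$ from the closed unit disc to $X\setminus D$ with $f(0)\notin Z$ satisfies
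$\dist(f(z),f(0))\le C\dist(f(0),Z)^{-C}|z|$.
\end{enumerate}
\end{thm}

Part (3) is a Schwarz lemma. It shows that $X\setminus D$ is hyperbolic modulo $Z$ for Cherry's analogue \cite{Ch2} of the Kobayashi semi-distance.

\begin{proof}[Proof of Theorem \ref{THM2} from Theorem \ref{THM1}]
Take $A$ very ample and $j>0$ such that $j(\omega_X+D)-A$ has a nonzero section. Apply Theorem \ref{THM1} with $\varepsilon=1/(2j)$ and add the zeros of this section to $Z$. By \eqref{FMT}, every $f:B\to X\setminus D$ with $f(1)\notin Z$ satisfies
\begin{equation}\label{E003}
T_A(f)\le C\big(1+\lambda_Z(f(1))\big).
\end{equation}
In (1) and (2), assume that the image is not in $Z$ and rescale $z$ so that $f(1)\notin Z$. For a section $x$ of $A$ not vanishing at $f(1)$, the sum $\sum\ord_\zeta(x\circ f)G(\zeta)$ is then bounded independently of $B$.

In (1), $G(\zeta)\to\infty$ as $r_+=1/r_-\to\infty$. So no such $x\circ f$ has a zero on $\Gm$, and $f$ is constant. In (2), put the puncture at $\infty$, fix $r_-$ and let $r_+\to\infty$. Then $G(\zeta)\to\log(1/r_-)>0$ for $|\zeta|>1$, so $x\circ f$ has finitely many zeros there. The ratios of such sections are units near $\infty$, hence meromorphic at $\infty$.

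In (3), let $x(z)$ be homogeneous coordinates of $f$ without common zeros, with $\|x(0)\|=1$. By \eqref{E003} for discs, $\log\|x(z)\|\le M=C(1+\lambda_Z(f(0)))$. Therefore $\|x(z)-x(0)\|\le e^M|z|$.
\end{proof}

As in \cite{C}, the curve is lifted to a jet space. Ordinary jets only produce differential equations for $f$. We use instead jets in the direction of an auxiliary prime $p$, that is, points with values in Witt vectors \cite{Gr,Bu}.

The idea of applying logarithmic Witt jets to these conjectures is due to \cite{O}, which we know only from the accounts in \cite[\S1]{GHX1} and \cite[\S1.4]{GHX2}. There they serve to put algebraic curves on hypersurfaces of bounded degree. Proposition \ref{PROP-SEC} is a version of the estimate described in those accounts, which goes back to Demailly \cite{D} (see also \cite{Ca}), and Lemma \ref{LEM-ZERO} may have an algebraic counterpart in \cite{O}. We use no result from \cite{O}, \cite{GHX1} or \cite{GHX2}.

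A theorem on algebraic curves controls only the reduction of an analytic curve. What is new here is the passage to transcendental curves: we lift an annulus to Witt vectors, and prove a zero estimate in a metric form, which forces $f(1)$ to be exponentially close to one fixed hypersurface. The method needs residue characteristic zero. It proves neither Conjecture \ref{CONJ} over $\BC$ nor its $p$-adic version.

\section{Reduction to arithmetic annuli in $X\setminus D$}

We first pass to a situation which can be reduced modulo almost every prime. The absolute value of $K$ is trivial on $\Qb\subset K$.

\begin{lem}\label{LEM-QBAR}
It suffices to prove Theorem \ref{THM1} when $(X,D,A)$ is defined over $\Qb$, with $Z$ defined over $\Qb$.
\end{lem}

\begin{proof}
The pair $(X,D)$ is defined over a subfield of $K$ finitely generated over $\Qb$. Spread it out to a smooth family and compactify the total space to a smooth projective pair $(\mathcal X,\mathcal D)$ over $\Qb$ with simple normal crossings. Then $X$ is a subvariety of $\mathcal X_K$ with trivial normal bundle and $\mathcal D|_X=D$. Hence $(\omega_{\mathcal X}+\mathcal D)|_X=\omega_X+D$. Being a generic fiber, $X$ lies in no proper closed subset of $\mathcal X$ defined over $\Qb$. So \eqref{MAIN} for $\mathcal X$ restricts to \eqref{MAIN} for $X$.
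\end{proof}

Over a trivially valued field, metrics and Weil functions are canonical. A point $P$ with values in a valued extension extends to the valuation ring, and $\|s(P)\|=|(s/e)(P)|$ for a local generator $e$ at the reduction of $P$. We use these metrics from now on. Global sections have norm at most $1$, $T_L$ is additive and functorial in $L$, and $T_L\ge0$ if $L$ is globally generated.

The next step adapts a device of Vojta \cite{V1}.

\begin{prop}\label{PROP-OMIT}
Suppose that for all $(X,D,A)$ over $\Qb$ and all $\varepsilon>0$ there are a proper closed subset $Z$ over $\Qb$ and a constant $C$ such that
\begin{equation}\label{OMIT}
T_{\omega_X+D}(f)\le\varepsilon T_A(f)+C\lambda_Z(f(1))
\end{equation}
for all $f:B\to X\setminus D$ with $f(1)\notin Z$. Then Theorem \ref{THM1} holds.
\end{prop}

\begin{proof}
Let $D_j=\{s_j=0\}$, $1\le j\le l$, be the components of $D$. Fix an integer $J\ge1$ and let $\CM=\{0,\dots,J\}^l\setminus\{0\}$. Let $Y$ be the variety of triples $(P,e,v)$, where $P\in X$, $e_j$ is a basis of the fiber of $\CO(D_j)$ at $P$, $v\in\BA^\CM$ and
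\begin{equation}\label{E101}
s_j(P)/e_j=\prod_{\mu\in\CM}v_\mu^{\mu_j}\qquad(1\le j\le l).
\end{equation}
Since $D$ has simple normal crossings, the map $(P,e)\mapsto(s_j(P)/e_j)$ to $\BA^l$ is smooth. So $Y$ is smooth over $\BA^\CM$, and $Y^\circ=\{\prod v_\mu\ne0\}\cong(X\setminus D)\times\Gm^\CM$ is dense in $Y$.

Choose a smooth projective compactification $\overline Y$, with boundary divisor $\partial=\overline Y\setminus Y$, such that $\overline Y\setminus Y^\circ$ has simple normal crossings and the birational map $\overline Y\to X\times(\BP^1)^\CM$ is a morphism. Put $V=\sum v_\mu^*\CO_{\BP^1}(1)$. Logarithmic forms pull back to logarithmic forms, and each component of $\overline Y\setminus Y^\circ$ outside $\partial$ is a zero of some $v_\mu$. Therefore the first of the two bundles
\begin{equation}\label{E102}
\omega_{\overline Y}+\partial+V-(\omega_X+D),\qquad c(A+V)-A'
\end{equation}
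has a nonzero section. So does the second, for $A'$ ample on $\overline Y$ and $c$ large, since $A+V$ is big.

Let $Z'$ be the set given by \eqref{OMIT} for $(\overline Y,\partial,A',\varepsilon')$, enlarged by the zeros of these two sections. Fix $\tau\in\Gm^\CM(\Qb)$ with $(X\setminus D)\times\{\tau\}\not\subset Z'$, and let
\[
Z=D\cup\{P\in X\setminus D:(P,\tau)\in Z'\}.
\]
Resolving the rational map $P\mapsto(P,\tau)$, we see that $\lambda_{Z'}(P,\tau)\le C\lambda_Z(P)$.

Now let $f:B\to X$ with $f(1)\notin Z$. For $\zeta\in f^{-1}(D)$, write $\ord_\zeta(s_j\circ f)=Jq_j+\mu_j$ with $0\le\mu_j<J$. Starting from $v=\tau$, for each such $\zeta$ multiply $v_\mu$ by $\varphi_\zeta$ if $\mu\ne0$, and for each $j$ multiply by $\varphi_\zeta^{q_j}$ the coordinate indexed by $J$ times the $j$-th unit vector. Then \eqref{E101} defines nowhere vanishing sections $e_j$. So $f$ lifts to $F:B\to Y$ with $F(1)=(f(1),\tau)$.

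Let $N=\sum\ord_\zeta(f^*D)G(\zeta)$. By \eqref{FMT}, $N\le c'T_A(f)+\lambda_D(f(1))$ with $c'$ independent of $J$. Since $|\varphi_\zeta|_\pm\ge1$, we have
\[
T_V(F)=\sum_\mu\langle\log|v_\mu|\rangle\le\min\big(N,\ N^{(1)}(f,D)+N/J\big).
\]
Applying \eqref{FMT} to the sections of \eqref{E102} and \eqref{OMIT} to $F$, we obtain
\[
\begin{split}
T_{\omega_X+D}(f)&\le T_V(F)+\varepsilon'c\,\big(T_A(f)+T_V(F)\big)+C\lambda_Z(f(1))\\
&\le N^{(1)}(f,D)+\Big(\frac{c'}J+\varepsilon'c(1+c')\Big)T_A(f)+C'\lambda_Z(f(1)).
\end{split}
\]
It remains to choose first $J$ large and then $\varepsilon'$ small.
\end{proof}

Replacing $A$ by a multiple, we assume that $A$ and $A\pm(\omega_X+D)$ are very ample. Let $X^\sharp$ be the variety of tuples $(P,x,x',y,y')$, where $P\in X\setminus D$, the vectors $x$ and $x'$ are homogeneous coordinates of $P$ for $A$ and $A+\omega_X+D$, and $x\cdot y=x'\cdot y'=1$. It is smooth and affine, and we embed it in an affine space. Since $\CO(B)$ is a principal ideal domain, every $f:B\to X\setminus D$ lifts to $X^\sharp$.

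Let $\pi$ be a variable with $0<|\pi|<1$, and suppose that $r_\pm\in|\pi|^\BZ$. For a ring $\Lambda$, let $\Lambda\langle B\rangle$ be the completion of $\Lambda[\pi^{\pm1},z^{\pm1}]$ for the maximum of the two norms
\[
\Big|\sum c_{ij}\pi^iz^j\Big|_\pm=\max_{c_{ij}\ne0}|\pi|^ir_\pm^j.
\]
A map $f:B\to X\setminus D$ over $\Qb((\pi))$ is called \emph{arithmetic} if it lifts to a point $F\in X^\sharp(\Lambda\langle B\rangle)$ for some finitely generated ring $\Lambda\subset\Qb$.

\begin{prop}\label{PROP-ARITH}
If \eqref{OMIT} holds for all arithmetic $f$, then it holds, with the same $Z$ and $C$, for all $f$ over all $K$.
\end{prop}

\begin{proof}
Lift $f$ to $F:B\to X^\sharp$. The terms of \eqref{OMIT} are continuous functions of $\theta_\pm$ and of the positive numbers
\begin{equation}\label{E103}
\|x\circ F\|_\pm,\quad\|x'\circ F\|_\pm,\quad\|x(F(1))\|,\quad\|x'(F(1))\|,\quad\max_g|g(F(1))|,
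\end{equation}
where $g$ runs over finitely many forms in $x$, of the same degree, defining $Z$. By continuity, we may assume that $r_\pm\in|\tau|^\BZ$ for some $\tau\in K$ with $0<|\tau|<1$. It suffices to find an arithmetic map on an annulus with the same radii for which the numbers \eqref{E103} are as close as we wish to those of $F$.

Let $I=(Q_1,\dots,Q_l)$ be the ideal of $X^\sharp$. By smoothness there is a polynomial map $\Theta$ of the affine space, defined over $\Qb$, with $\Theta\equiv\mathrm{id}$ modulo $I$ and $Q_i\circ\Theta\in I^2$. Hence there is an integer $d$ with the following property. If a tuple $\Gamma$ of functions on $B$ has norm at most $M\ge1$, and $\|Q(\Gamma)\|\le\delta<M^{-d}$, then the iterates $\Theta^j(\Gamma)$ converge to a point of $X^\sharp$ within $M^d\delta$ of $\Gamma$.

Truncate $F$ to a tuple $\Gamma$ of Laurent polynomials with the same norm and the same numbers \eqref{E103}, and with $\|Q(\Gamma)\|$ as small as we wish. Each of these quantities is the maximum of the absolute values of finitely many polynomials over $\Qb$ in $\tau^{\pm1}$ and the coefficients of $\Gamma$. They can be prescribed to any accuracy by strict inequalities between powers of these absolute values and powers of $|\tau|$.

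The theory of nontrivially valued algebraically closed fields eliminates quantifiers \cite{R}. So this finite system of inequalities, together with $0<|\tau|<1$, has a solution $(\Gamma',\tau')$ in Puiseux series over $\Qb$. As the inequalities are strict, we may truncate these series and assume that they lie in $\Qb[\pi^{\pm1}]$. Normalize $|\pi|$ by $|\tau'|=|\tau|$. Then $\lim\Theta^j(\Gamma')$ is the required point, with $\Lambda$ generated by the coefficients of $\Gamma'$, $\Theta$ and $Q$.
\end{proof}

Let $n=\dim X\ge1$ and fix $x_0,\dots,x_n\in H^0(X,A)$ without common zeros. One of them has norm $1$ at $f(1)$. Treating the $n+1$ cases separately and taking the union of the exceptional sets, we are reduced to proving \eqref{OMIT} under the following hypotheses.
\begin{itemize}
\item[{\bf A1.}] $(X,D)$ is defined over $\Qb$, the bundles $A$ and $A\pm(\omega_X+D)$ are very ample, and $\varepsilon\le1$.
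\item[{\bf A2.}] The map $f:B\to X\setminus D$ is arithmetic.
\item[{\bf A3.}] $\|x_0(f(1))\|=1$.
\end{itemize}

\section{Proof of Theorem \ref{THM1}}

\subsection{Lifts to the Witt jet space}

Let $k\ge1$ be an integer, to be chosen in Proposition \ref{PROP-SEC}. For every prime $p$, fix an embedding $\Qb\subset\overline{\mathbb Q}_p$ and put $\F=\overline{\F}_p$. A finitely generated subring of $\Qb$ lies in the ring of Witt vectors of $\F$ for all large $p$. We always take $p$ so large that the finitely many objects we choose over $\Qb$ are defined over this ring and keep their properties modulo $p$.

For an $\F$-algebra $S$, let $W(S)$ be the ring of Witt vectors $a=(a_0,\dots,a_k)=\sum V^j[a_j]$ of length $k+1$. The $j$-th component of $a\pm b$ is a polynomial which is homogeneous of degree $p^j$ if $a_i$ and $b_i$ are given degree $p^i$, and
\begin{equation}\label{E201}
V^i[x]\cdot V^j[y]=V^{i+j}[x^{p^j}y^{p^i}].
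\end{equation}
Thus the kernel of $a\mapsto a_0$ has vanishing $(k+1)$-st power. Applying this to $[a_0]-a$, we get
\begin{equation}\label{E202}
[a_0]^{k+1}\in a\,W(S).
\end{equation}
The letter $\BK$ will denote a valued field containing $\F$, with valuation ring $\CO$. On $W(\BK)$, the norm $\|a\|=\max|a_j|^{1/p^j}$ is ultrametric and submultiplicative. For $a\in X(W(S))$ we write $a_0\in X(S)$ for its image.

Cover $X$ by finitely many affine \emph{charts} $U$ on which $A$ and $\omega_X+D$ are trivialized, with \'etale coordinates $t_1,\dots,t_n$ such that $D\cap U$ is defined by the product of some of them. We call these the \emph{boundary coordinates}. Let
\[
S_U=\CO(U_\F)[y_{ij}:1\le i\le n,\ 1\le j\le k],\qquad\eta_i=(0,y_{i1},\dots,y_{ik}).
\]
By \'etaleness, there is a unique $a\in U(W(S_U))$ over the tautological point with
\begin{equation}\label{E203}
t_i(a)=\begin{cases}[t_i](1+\eta_i)&\text{if $t_i$ is a boundary coordinate,}\\ [t_i]+\eta_i&\text{otherwise.}\end{cases}
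\end{equation}
Away from $D$, the scheme $\Spec S_U$ represents $S\mapsto U(W(S))$, so these schemes glue over $X\setminus D$. We give $y_{ij}$ the \emph{weight} $jp^j$.

\begin{lem}\label{LEM-GLUE}
The polynomials of weight at most $m$ in the rings $S_U$ glue to a vector bundle $E_m$ on $X_\F$. It has a filtration with quotients
\begin{equation}\label{E204}
\bigotimes_{j=1}^k\Sym^{l_j}\big((\Fr^j)^*\Omega_X(\log D)\big),\qquad\sum_jjp^jl_j\le m,
\end{equation}
where $\Fr$ is the absolute Frobenius.
\end{lem}

\begin{proof}
We work on a small affine open subset of $U\cap U'$. Let $\CW\subset W(S_U)$ consist of the vectors whose $j$-th component has weight at most $jp^j$ for all $j$. By homogeneity and \eqref{E201}, it is a subring. It contains the $t_i(a)$, and hence, by \'etaleness, $g(a)$ for every regular function $g$.

A boundary coordinate $t_i'$ of $U'$ is either a unit $g$, or $gt_l$ with $g$ a unit and $t_l$ a boundary coordinate of $U$. Accordingly $1+\eta_i'$ is $g(a)/[g]$ or $(1+\eta_l)g(a)/[g]$. For the other coordinates, $\eta_i'=t_i'(a)-[t_i']$. In all cases $\eta_i'\in\CW$. So $y'_{ij}$ is regular, of weight at most $jp^j$, and $E_m$ is well defined.

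Let $\delta_l=t_l\,\partial/\partial t_l$ for boundary coordinates and $\delta_l=\partial/\partial t_l$ otherwise. Modulo $V^{j+1}$, adding $c_l$ to $y_{lj}$ for each $l$ adds $V^j[\sum_l(\delta_lg)^{p^j}c_l]$ to $g(a)$, by \eqref{E201}. Consequently
\[
y'_{ij}=\sum_lM_{il}^{p^j}y_{lj}+\big(\text{a polynomial in the }y_{lj'}\text{ with }j'<j\big),
\]
where $(M_{il})$ is the transition matrix of $\Omega_X(\log D)$. Ordering the multidegrees $(l_k,\dots,l_1)$ lexicographically gives the filtration.
\end{proof}

We call $a\in(X\setminus D)(W(\BK))$ \emph{integral} if it lies in $U(W(\CO))$ for some chart $U$ and $t_i(a)\in[\CO]\cdot W(\CO)^\times$ for each boundary coordinate. Then all $y_{ij}(a)$ lie in $\CO$.

\begin{lem}\label{LEM-LIFT}
Let $f$ be arithmetic. For all large $p$ it has a reduction $\bar f:B\to X\setminus D$ over $\F((\pi))$, with the same $T_A$ and $T_{\omega_X+D}$, and $\bar f$ lifts to a point
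\[
\bff\in(X\setminus D)\big(W(\F\langle B\rangle)\big)
\]
which is integral for both Gauss norms and whose value $\bff(1)$ is integral. A given section of a multiple of $A$ has the same norm at $f(1)$ and $\bar f(1)$ for all large $p$.
\end{lem}

\begin{proof}
The map $\Lambda\to W(\F)$ and the rules $\pi\mapsto[\pi]$, $z\mapsto[z]$ define a homomorphism $\iota$ on $\Lambda[\pi^{\pm1},z^{\pm1}]$ with $\|\iota(g)\|_\pm\le|g|_\pm$. It extends by continuity to $\iota:\Lambda\langle B\rangle\to W(\F\langle B\rangle)$, and $\iota(g)_0$ is the reduction $\bar g$. Let $\bff$ be the image of $\iota(F)$ in $X\setminus D$ and let $\bar f=\bff_0$.

For a given $g\ne0$ and all large $p$, we have $|\bar g|_\pm=|g|_\pm$. Then $\iota(g)/[\bar g]$ has norm at most $1$ and initial component $1$, so
\begin{equation}\label{E205}
\iota(g)\in[\bar g]\cdot W(\CO)^\times
\end{equation}
for the valuation ring $\CO$ of either Gauss norm. The same holds after setting $z=1$, if $g(1)\ne0$. This proves the assertions on heights and norms.

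Divide the homogeneous coordinates of $\bff$ by one of largest norm. By \eqref{E205}, we obtain a point of $X(W(\CO))$, which lies in a chart since $W(\CO)$ is local. Near its closed point, a boundary coordinate is either a unit, or a unit times the dehomogenization of one of finitely many fixed forms generating the ideals of the components of $D$. Applying \eqref{E205} to these forms gives the integrality.
\end{proof}

\subsection{Some Numerical Results}

Put $\beta=(1+\frac12+\dots+\frac1k)/(nk+1)<1$, and for $m\ge1$ let
\begin{equation}\label{E206}
b=\lfloor\beta m\rfloor,\qquad\CL=\lfloor\varepsilon b\rfloor A-b(\omega_X+D).
\end{equation}

\begin{prop}\label{PROP-SEC}
There is an integer $k$ such that $H^0(X_\F,E_m\otimes\CL)\ne0$ for all large $p$ and all $m$ large in terms of $p$.
\end{prop}

\begin{proof}
Resolving a rational section of the flag bundle, we find a smooth projective $X'$ over $\Qb$ and a birational morphism $\nu:X'\to X$ such that $\nu^*\Omega_X(\log D)$ is filtered with line bundle quotients $L_1,\dots,L_n$. Choose a smooth very ample divisor $H$ on $X'$ with all $H\pm L_i$ very ample, and an integer $c_1$ with $c_1\nu^*A-H$ effective. Reduce these data modulo $p$ and put $e=\lfloor\varepsilon b/c_1\rfloor$.

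Since $\nu_*\CO_{X'}=\CO_X$, it suffices to find a nonzero section of $\nu^*E_m\otimes\CO(eH-b\sum L_i)$. By Lemma \ref{LEM-GLUE}, this bundle is filtered by the line bundles
\[
M=eH+\sum_i(w_i-b)L_i,\qquad w_i=\sum_jp^jl_{ij},
\]
indexed by the integers $l_{ij}\ge0$ with $\sum jp^jl_{ij}\le m$. The number $h^0-h^1$ of an extension is at least the sum of those of its two ends. So it suffices to show that $(h^0-h^1)(M)$ has positive average.

Let $\Delta=\sum|w_i-b|$. Put $M^+=M$ if $\Delta\le e/2$ and $M^+=M+\Delta H$ otherwise. Then $M^+-(e/2)H$ is nef. By Fujita's theorem \cite{F}, a nef line bundle twisted by a sufficiently large multiple of $H$ has no higher cohomology, uniformly in the nef bundle. Hence for large $m$,
\[
(h^0-h^1)(M^+)=\chi(M^+)\ge(e/2)^nH^n/n!-O(m^{n-1}).
\]
If $\Delta>e/2$, we descend from $M^+$ to $M$ by restricting $\Delta$ times to $H$. For $1\le j\le\Delta$, the bundle $4\Delta H-(M+jH)$ is globally generated. So each step lowers $h^0-h^1$ by at most $h^0(H,4\Delta H)$, which for large $m$ is given by the Hilbert polynomial of $H$. Therefore
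\begin{equation}\label{E207}
(h^0-h^1)(M)\ge(e/2)^nH^n/n!-C\Delta^n-O(m^{n-1})
\end{equation}
with $C$ independent of $k$, $p$ and $m$.

As $m\to\infty$, the points $\xi_{ij}=jp^jl_{ij}/m$ become equidistributed in the simplex $\{\xi\ge0,\ \sum\xi_{ij}\le1\}$ of dimension $nk$, and $w_i/m=\sum_j\xi_{ij}/j$. Take $nk+1$ independent exponential random variables $Y_\alpha$ of mean $1$, with sum $S$. Then $nk$ of the ratios $Y_\alpha/S$ form a uniform point $\xi$ of the simplex, independent of $S$. We have
\[
S\Big(\sum_j\frac{\xi_{ij}}j-\beta\Big)=\sum_\alpha c_\alpha(Y_\alpha-1),
\]
where $(c_\alpha)$ is the vector $(1,\frac12,\dots,\frac1k,0,\dots,0)$ minus its mean $\beta$. As $\sum c_\alpha^2<2$, the $n$-th absolute moment of the right side is bounded in terms of $n$, by the Marcinkiewicz--Zygmund inequality. The $n$-th moment of $S$ is at least $(nk+1)^n$.

So the average of $(\Delta/m)^n$ has a limit at most $C_n(nk+1)^{-n}$, while $e/m\to\varepsilon\beta/c_1$. Since $(nk+1)\beta\to\infty$ as $k\to\infty$, the average of \eqref{E207} is positive for a suitable $k$, independent of $p$, and all large $m$.
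\end{proof}

We fix this $k$, and let $\sigma$ be a nonzero section of $E_m\otimes\CL$. The constants $c$, $c_0$, $d$ and $C_i$ below are independent of $p$, $m$ and $f$.

\subsection{Translation of Witt points}

Put $u_i=x_i/x_0$. Choose a nonzero $h\in H^0(X,dA)$ which is divisible by $x_0$ and vanishes on $D$ and on the ramification locus of $(x_0:\dots:x_n)$. On $X_h=\{h\ne0\}$, the $u_i$ are \'etale coordinates and $\CL$ is generated by
\[
\ell=x_0^{\lfloor\varepsilon b\rfloor}\omega^{-b},\qquad\omega=du_1\wedge\dots\wedge du_n.
\]
On a chart $U$ we regard $h$, $x_0$, $\omega$ and $\ell$ as functions. They are units on $U\cap X_h$, as are the boundary coordinates.

Each derivation $\partial/\partial u_i$ raises the order of poles along $h=0$ by a bounded amount. So for a large integer $c_0$, the formula
\begin{equation}\label{E208}
\Phi_s(g)=\sum_\alpha h^{c_0|\alpha|}\,\frac{1}{\alpha!}\frac{\partial^\alpha g}{\partial u^\alpha}\,s^\alpha
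\end{equation}
defines a homomorphism $\CO(U)\to\CO(U)[[s_1,\dots,s_n]]$, and
\begin{equation}\label{E209}
\Phi_s(g)/g\in1+(s)\,\CO(U)[[s]]
\end{equation}
when $g$ is $h$, $x_0$, $\omega$ or a boundary coordinate, hence also for $g=\ell$. Both statements remain true over the Witt vectors of $\F$ for large $p$. Indeed, the divided derivatives have no denominators on $U\cap X_h$, by \'etaleness, and $h$ is not a zero divisor modulo $p$.

Given $a\in U(W(S))$ and a topologically nilpotent $s\in W(S)^n$, we obtain a point $\Phi_s(a)\in U(W(S))$. Where $h$ is invertible, its $u$-coordinates are $u(a)+h(a)^{c_0}s$.

Now let $s=(s_{ij})$, $1\le i\le n$, $0\le j\le k$, be $n$ Witt vectors with indeterminate components, and put $\deg s_{ij}=p^j$. For $a\in X_h(W(S))$, let $a\oplus s\in X_h(W(S[[s]]))$ be the unique point reducing to $a$ with $u$-coordinates $u(a)+s$. Expand
\[
(\sigma/\ell)(a\oplus s)=\sum_\gamma\sigma_\gamma(a)s^\gamma.
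\]
The coefficients $\sigma_\gamma(a)$ are functorial in $S$. We write $\deg\gamma$ for the degree of $s^\gamma$ and put $c=c_0(k+1)$.

\begin{lem}\label{LEM-LOCAL}
If $a\in X_h(W(\BK))$ is integral, then for all $\gamma$,
\begin{equation}\label{E210}
|\sigma_\gamma(a)|\cdot\|\ell(a_0)\|\cdot\|h(a_0)\|^{c\deg\gamma}\le1.
\end{equation}
\end{lem}

\begin{proof}
Work in a chart $U$ in which $a$ is integral and put $h_0=h(a_0)$. By \eqref{E202}, $[h_0]^cs=h(a)^{c_0}s'$ for some $s'\in W(\CO[[s]])^n$ vanishing at $s=0$. Hence
\[
a\oplus[h_0]^cs=\Phi_{s'}(a)\in U\big(W(\CO[[s]])\big).
\]
By \eqref{E209}, passing from $a$ to this point multiplies the boundary coordinates and $\ell$ by units. So its coordinates $y_{ij}$ lie in $\CO[[s]]$, and
\begin{equation}\label{E211}
\Psi(s)=\ell(a_0)\,(\sigma/\ell)(a\oplus[h_0]^cs)\in\CO[[s]].
\end{equation}
The coefficient of $s^\gamma$ in $\Psi$ is $\sigma_\gamma(a)\ell(a_0)h_0^{c\deg\gamma}$.
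\end{proof}

Suppose that $h(f(1))\ne0$ and that $p$ is large for $f$. We regard $B$ as an annulus over the completed algebraic closure of $\F((\pi))$, where \eqref{FMT} holds as well. Then $\sigma_\gamma(\bff)\,\ell\,h^{c\deg\gamma}$ is a meromorphic section of $\bar f^*(\CL+cd(\deg\gamma)A)$.

The point $\bff$ is integral for each valuation $\ord_\zeta$, because it is regular on $B$ and omits $D$. It is integral for the two Gauss norms by Lemma \ref{LEM-LIFT}. By Lemma \ref{LEM-LOCAL}, our section therefore has no poles, and its norm is at most $1$ at both ends of $B$. So \eqref{FMT} improves \eqref{E210} at the base point $a=\bff(1)$ to
\begin{equation}\label{E212}
|\sigma_\gamma(a)|\cdot\|\ell(a_0)\|\cdot\|h(a_0)\|^{c\deg\gamma}\le\exp\big(T_\CL(f)+cd(\deg\gamma)T_A(f)\big).
\end{equation}

\subsection{Construction of the exceptional hypersurface}

Let $\F[u]$ be the polynomial ring in the Witt components $u_{ij}$ of $u_1,\dots,u_n$, graded by $\deg u_{ij}=p^j$. For $P\in\F[u]$, $v\in W(\CO)^n$ and $0<\rho\le1$, write $P(v+s)=\sum c_\gamma s^\gamma$, where $v+s$ is the sum of Witt vectors, and define
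\[
|P|_{v,\rho}=\max_\gamma|c_\gamma|\rho^{\deg\gamma}.
\]

\begin{prop}\label{PROP-POLY}
There is a nonzero $P\in\F[u]$ of degree at most $C_1m$, depending only on $\sigma$, with the following property. If $f$ satisfies A2 and A3, $h(f(1))\ne0$ and $p$ is large for $f$, then $v=u(\bff(1))$ lies in $W(\CO)^n$ and
\begin{equation}\label{E213}
|P|_{v,\rho}\le\exp T_\CL(f),\quad\text{where}\quad\rho=\|h(f(1))\|^c\exp\big(-cd\,T_A(f)\big).
\end{equation}
\end{prop}

\begin{proof}
We first bound $\sigma$ at an arbitrary point $a\in X_h(W(\BK))$. Choose a chart with $a_0\in U(\CO)$, and let $a^*\in U(W(\CO))$ be the point over $a_0$ with $t_i(a^*)=[t_i(a_0)]$ for all $i$. By \'etaleness,
\[
a=\Phi_{s'}(a^*),\qquad s'=h(a^*)^{-c_0}\big(u(a)-u(a^*)\big).
\]
Here $s'$ has vanishing initial components, so only the terms with $|\alpha|\le k$ occur in \eqref{E208}. Put $\Xi=\max(1,\|u(a)\|)/\|h(a_0)\|$. Since $hu_i$ is regular on $U$, \eqref{E202} gives $\|s'\|\le\Xi^{(c_0+1)(k+1)}$. By \eqref{E203}, \eqref{E208} and \eqref{E209}, it follows that $\|\eta_i(a)\|\le\Xi^{C_2}$. Hence $\|\sigma(a)\|\le\Xi^{C_2m}$.

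Since $b\le m$, there is an integer $C_3$ with $\|h\|^{C_3m}\le\|h\|^{C_2m}\|\ell\|$ everywhere. Also $\|x_0(a_0)\|^{-1}\le\max(1,\|u(a)\|)$. So the function $\sigma'=(h/x_0^d)^{C_3m}\sigma/\ell$ satisfies
\begin{equation}\label{E214}
|\sigma'(a)|\le\max(1,\|u(a)\|)^{C_4m}.
\end{equation}

The function field of the Witt jet space of $X_h$ is an extension of degree $A^n$ of the fraction field of $\F[u]$. Let
\begin{equation}\label{E215}
(\sigma')^l+P_1(\sigma')^{l-1}+\dots+P_l=0,\qquad l\le A^n,
\end{equation}
be the minimal equation of $\sigma'$. Applying \eqref{E214} to the generic point, we get $|P_i|\le\max(1,\|u\|)^{iC_4m}$ for every valuation of the fraction field of $\F[u]$. The valuations attached to irreducible polynomials show that $P_i\in\F[u]$, and the degree valuation shows that $\deg P_i\le iC_4m$. We take $P=P_l\ne0$.

Now let $a=\bff(1)$. It is integral and $x_0(a_0)$ is a unit by A3, so $v=u(a)\in W(\CO)^n$. By \eqref{E209} and the choice of $C_3$, the series $\sigma'(a\oplus[h_0]^cs)$ lies in $\Psi\,\CO[[s]]$, with $\Psi$ as in \eqref{E211}. By \eqref{E215}, so does $P(v+[h_0]^cs)$. Finally, \eqref{E212} says that $\Psi$ has Gauss norm at most $\exp T_\CL(f)$ for the radii $|s_{ij}|=\exp(-p^jcd\,T_A(f))\le1$. This is \eqref{E213}.
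\end{proof}

Next we eliminate the variables $u_{ij}$ with $j\ge1$. This step has no analogue for ordinary jets. Put $\kappa=(k+1)(2n+1)$.

\begin{lem}\label{LEM-ZERO}
For every integer $N_k\ge1$ there is an integer $N_0$ such that the following holds for all large $p$ and all powers $q$ of $p$. For each nonzero $P\in\F[u]$ of degree at most $N_kqp^k$, there is a nonzero $R\in\F[u_{10},\dots,u_{n0}]$ of degree at most $N_0$ such that
\begin{equation}\label{E216}
|P|_{v,\rho}\le\rho^{\kappa qp^k}\quad\Longrightarrow\quad|R(v_0)|\le\rho
\end{equation}
for all $\BK$, all $v\in W(\CO)^n$ and all $0<\rho\le1$.
\end{lem}

Let us finish the proof of the theorem assuming this. Fix an integer $m_0$ with $\varepsilon\beta m_0\ge2\kappa cd$. For each large $p$, take a power $q$ of $p$ so large that Proposition \ref{PROP-SEC} applies to $m=m_0qp^k$. Then $\varepsilon b\ge\kappa cd\,qp^k$. Proposition \ref{PROP-POLY} and Lemma \ref{LEM-ZERO}, with $N_k=\lceil C_1m_0\rceil$, give a nonzero polynomial $R_p$ of degree at most $N_0$. It does not depend on $f$, and $N_0$ does not depend on $p$.

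Let $f$ satisfy A2 and A3 with $h(f(1))\ne0$. Put $\lambda=-\log\|h(f(1))\|$ and suppose that
\begin{equation}\label{E217}
T_{\omega_X+D}(f)>2\varepsilon T_A(f)+\varepsilon\lambda.
\end{equation}
Then by \eqref{E206},
\[
T_\CL(f)\le-\varepsilon b\,\big(T_A(f)+\lambda\big)\le\kappa qp^k\log\rho.
\]
Combining \eqref{E213} and \eqref{E216}, we find that for all large $p$,
\begin{equation}\label{E218}
|R_p(u(\bar f(1)))|\le\rho\le\exp(-T_A(f)).
\end{equation}

We now return to characteristic zero. Let $\Sigma$ be the space of polynomials of degree at most $N_0$ in $u_1,\dots,u_n$ over $\Qb$. A subspace of $\Sigma$ has a reduction modulo almost all $p$, and the reduction of an intersection is the intersection of the reductions for almost all $p$. Choose a subspace $\Sigma_0$ of least dimension whose reduction contains $R_p$ for infinitely many $p$. Since $R_p\ne0$, we can pick a nonzero $R\in\Sigma_0$. This choice is independent of $f$.

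For $f$ satisfying \eqref{E217}, consider
\[
\Sigma_f=\big\{Q\in\Sigma:\ |Q(u(f(1)))|\le\exp(-T_A(f))\big\}.
\]
It is a subspace, as $\Qb$ is trivially valued. Take a basis of $\Sigma$ whose nonzero values at $u(f(1))\in\Qb[[\pi]]^n$ have distinct orders in $\pi$. For large $p$, its reduction is a basis whose values at $u(\bar f(1))$ have the same orders. So \eqref{E218} means that $R_p$ lies in the reduction of $\Sigma_f$ for all large $p$. By minimality, $\Sigma_0\cap\Sigma_f=\Sigma_0$, and thus $R\in\Sigma_f$.

Let $\widetilde R=x_0^{N_0}R(u)$, a nonzero section of $N_0A$. By A1 and A3, we have shown that \eqref{E217} implies
\[
T_{\omega_X+D}(f)\le T_A(f)\le-\log\|\widetilde R(f(1))\|.
\]
Whether or not \eqref{E217} holds, we obtain \eqref{OMIT} with $Z=\{h\widetilde R=0\}$ and with $2\varepsilon$ in place of $\varepsilon$. Theorem \ref{THM1} follows, and only Lemma \ref{LEM-ZERO} is left to prove.

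\begin{proof}[Proof of Lemma \ref{LEM-ZERO}]
Say that a polynomial has \emph{level} $j$ if it involves only the $u_{il}$ with $l\le j$. We abbreviate $|\cdot|_{v,\rho}$ to $|\cdot|$. This norm is multiplicative, and at most $1$ on $\CO[u]$. We use two constructions, neither of which depends on $(v,\rho)$. The first is the extraction of Frobenius roots, as in \cite{BMS}.

\smallskip
(a) \emph{If $P\ne0$ has level $j$ and $q$ is a power of $p$, there is $Q\ne0$ of level $j$ with $\deg Q\le(\deg P)/q$ and $|Q|^q\le\rho^{-2nqp^j}|P|$.}

Since $\F$ is perfect, we can write $P=\sum u^\alpha Q_\alpha^q$, where all entries of $\alpha$ are less than $q$. Let $Q$ be any nonzero $Q_\alpha$. The substitution $u=v+s$ identifies $\CO[u]$ with $\CO[s]$, both taken in level $j$. It also identifies the $\CO$-subalgebras generated by the $q$-th powers of the variables; call this subalgebra $S$. Both $\{u^\alpha\}$ and $\{s^\alpha\}$ are bases over $S$.

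Write $P=\sum s^\alpha H_\alpha$ with $H_\alpha\in S$. Distinct terms have no monomial in $s$ in common, and
\[
\deg s^\alpha\le nq(1+p+\dots+p^j)\le2nqp^j.
\]
Hence $|H_\alpha|\le\rho^{-2nqp^j}|P|$. As $Q^q$ is an $S$-linear combination of the $H_\alpha$, (a) follows.

\smallskip
(b) \emph{Let $P\ne0$ have level $j\ge1$ and degree at most $Np^j$, and suppose that $p>M=\binom{N+n}{n}$. Then there is $Q\ne0$ of level $j-1$ with $\deg Q\le MNp^j$ and $|Q|\le\rho^{-p^j}|P|$.}

Adding $V^{j-1}[t]$ to $u_i$ adds $t$ to $u_{i,j-1}$ and adds $\big(u_{i,j-1}^p+t^p-(u_{i,j-1}+t)^p\big)/p$ to $u_{ij}$. Its derivative at $t=0$ is, in level $j$, the vector field
\[
\nabla_i=\frac{\partial}{\partial u_{i,j-1}}-u_{i,j-1}^{p-1}\frac{\partial}{\partial u_{ij}}.
\]
It is invariant under Witt translation, so it has the same expression in $s$. It lowers degrees by $p^{j-1}$. Therefore
\begin{equation}\label{E219}
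|\nabla_iP|\le\rho^{-p^{j-1}}|P|.
\end{equation}
The operator $\nabla_i^p$ is again a derivation. It sends $u_{ij}$ to $-(p-1)!=1$ and kills the other variables, that is,
\begin{equation}\label{E220}
\nabla_i^p=\partial/\partial u_{ij}.
\end{equation}

Let $\F'$ be the field of rational functions of level $j-1$. The polynomial $P$ and all its iterated $\nabla$-derivatives lie in the $\F'$-space of polynomials of degree at most $N$ in $u_{1j},\dots,u_{nj}$, which has dimension $M$. By the Leibniz rule, the derivatives of order less than $M$ already span an $\F'$-subspace $\Pi$ stable under all $\nabla_i$. By \eqref{E220}, $\Pi$ is stable under all $\partial/\partial u_{ij}$. Since $\Pi\ne0$ and $N<p$, we conclude that $1\in\Pi$.

Choose a basis $Q_1,\dots,Q_l$ of $\Pi$ among these derivatives, and let $Q$ be a nonzero maximal minor of its matrix of coefficients. Then $Q$ has level $j-1$ and degree at most $MNp^j$. By Cramer's rule applied to $1\in\Pi$, it is a combination of $Q_1,\dots,Q_l$ with coefficients in $\F[u]$. So \eqref{E219} gives $|Q|\le\rho^{-Mp^{j-1}}|P|\le\rho^{-p^j}|P|$, which is (b).

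\smallskip
Now define $N_{j-1}=\binom{N_j+n}{n}N_j$ for $j=k,\dots,1$, and let $p>N_0$. Apply (a) to the given $P$ and $q$. Then apply $k$ times (b) followed by (a) with $q=p$. We obtain nonzero polynomials $R_k,\dots,R_0$, where $R_j$ has level $j$ and degree at most $N_jp^j$. If $|P|\le\rho^{\kappa qp^k}$, then by induction
\[
|R_j|\le\rho^{\kappa_jp^j},\qquad\kappa_j=\kappa-2n-(k-j)(2n+1).
\]
Since $\kappa_0=1$, the polynomial $R=R_0$ satisfies $|R(v_0)|\le|R|_{v,\rho}\le\rho$.
\end{proof}

\begin{thebibliography}{GHX2}

\bibitem[B]{B} V. Berkovich, {\it Spectral Theory and Analytic Geometry over Non-Archimedean Fields\/}, Amer. Math. Soc., 1990.

\bibitem[BMS]{BMS} M. Blickle, M. Musta\c t\u a and K. Smith, Discreteness and rationality of $F$-thresholds, {\it Michigan Math. J.\/} {\bf 57} (2008).

\bibitem[Bu]{Bu} A. Buium, Geometry of $p$-jets, {\it Duke Math. J.\/} {\bf 82} (1996).

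\bibitem[Ca]{Ca} B. Cadorel, Generalized algebraic Morse inequalities and Hasse--Schmidt jet differentials, arXiv:2604.19207.

\bibitem[C]{C} X. Chen, On Vojta's $1+\varepsilon$ conjecture, arXiv preprint (2007), with erratum.

\bibitem[Ch1]{Ch1} W. Cherry, Non-Archimedean analytic curves in abelian varieties, {\it Math. Ann.\/} {\bf 300} (1994).

\bibitem[Ch2]{Ch2} W. Cherry, A non-Archimedean analogue of the Kobayashi semi-distance and its non-degeneracy on abelian varieties, {\it Illinois J. Math.\/} {\bf 40} (1996).

\bibitem[D]{D} J.-P. Demailly, Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture, {\it Pure Appl. Math. Q.\/} {\bf 7} (2011).

\bibitem[F]{F} T. Fujita, Vanishing theorems for semipositive line bundles, in Lecture Notes in Math. {\bf 1016}, Springer, 1983.

\bibitem[Gr]{Gr} M. Greenberg, Schemata over local rings, {\it Ann. of Math.\/} {\bf 73} (1961).

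\bibitem[G]{G} P. Griffiths, Holomorphic mappings: survey of some results and discussion of open problems, {\it Bull. Amer. Math. Soc.\/} {\bf 78} (1972).

\bibitem[GHX1]{GHX1} B. Guo, L. Hou and S.-Y. Xie, Entire curves on surfaces of log general type, arXiv:2612.24584.

\bibitem[GHX2]{GHX2} B. Guo, L. Hou and S.-Y. Xie, A sharp second main theorem for entire curves on surfaces, arXiv:2612.40979.

\bibitem[JV]{JV} A. Javanpeykar and A. Vezzani, Non-archimedean hyperbolicity and applications, {\it J. Reine Angew. Math.\/} {\bf 778} (2021).

\bibitem[KT]{KT} Ha Huy Khoai and Mai Van Tu, $p$-adic Nevanlinna--Cartan theorem, {\it Internat. J. Math.\/} {\bf 6} (1995).

\bibitem[M]{M} M. McQuillan, Old and new techniques in function field arithmetic, preprint.

\bibitem[Mo]{Mo} J. Morrow, Non-Archimedean entire curves in closed subvarieties of semi-abelian varieties, {\it Math. Ann.\/} {\bf 379} (2021).

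\bibitem[O]{O} OpenAI, preprint on Vojta's conjecture (2026), reference 115 of \cite{GHX1}.

\bibitem[R]{R} A. Robinson, {\it Complete Theories\/}, North-Holland, 1956.

\bibitem[Ru]{Ru} M. Ru, A note on $p$-adic Nevanlinna theory, {\it Proc. Amer. Math. Soc.\/} {\bf 129} (2001).

\bibitem[V1]{V1} P. Vojta, On the $abc$ conjecture and diophantine approximation by rational points, {\it Amer. J. Math.\/} {\bf 122} (2000).

\bibitem[V2]{V2} P. Vojta, Diophantine approximation and Nevanlinna theory, in Lecture Notes in Math. {\bf 2009}, Springer, 2011.

\bibitem[Y]{Y} K. Yamanoi, The second main theorem for small functions and related problems, {\it Acta Math.\/} {\bf 192} (2004).

\end{thebibliography}
\end{document}
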